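# Complex scaling for media that are polyhedral at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the scalar Helmholtz equation, in any dimension, for media built from finitely many half-spaces, cylinders and bounded pieces. The coefficients may jump and may differ from one direction at infinity to another. For open media we prove, at every positive frequency, that there are no trapped modes, that limiting absorption holds, and that complex scaling of any slope is well posed and can be truncated with exponentially small error. For piecewise constant media we prove the same solvability and accuracy for the complexified boundary integral equation on the physical interfaces. The method also excludes positive eigenvalues of hard-core $N$-body Hamiltonians for every $N$.

## 1. Introduction

Consider
$$-\nabla\cdot(a\nabla u)-ak^2u=af,\tag{1}$$
where $a$ and $k$ are bounded above and below by positive constants and the interfaces extend to infinity. Coordinate complexification [1, 2] deforms the interfaces into complex space, where outgoing waves decay, and then truncates them. Its intended applications include layered media and networks of open waveguides. The best previous results known to me are the following.

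- **Complexified integral equations.** Solvability and exponential accuracy are proved for a locally perturbed half-plane with a Dirichlet [1] or impedance [4] condition. They are also proved for a straight junction of two planar waveguides, using layered Green's functions on a fictitious interface [3]. That paper leaves open the application of the method of [2] to waveguides. Volume truncation by perfectly matched layers is understood for special backgrounds, such as two layers [5].
- **Uniqueness and limiting absorption.** These are known for perturbed stratified media [6], for two unbounded media under geometric conditions [7], and for networks of smooth waveguides in one homogeneous background [8, 9].
- **Trapped modes with several backgrounds.** They are excluded for planar junctions with $a=1$ whose branches meet at angles of at least $\pi/2$ [10].
- **Hard-core $N$-body systems.** Absence of positive eigenvalues was posed as a problem in [11]. It was proved in [12] for $N=2$ and strictly convex obstacles.

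Theorems A–C below allow any dimension, any number of branches and backgrounds, any angles, and discontinuous $a$ and $k$. They cover, for example, an arbitrary junction of three-dimensional waveguides on a layered substrate, penetrable wedges and polyhedral cones, and triple junctions. Theorem D settles the hard-core problem for all $N$, without convexity.

I use the convex functions of Graf [13] and Yafaev [14], and the methods of Mourre [15] and Froese–Herbst [16]. Graf's vector field was used for small complex distortions by Gérard [17] and for hard cores in [11]. Scaling by convex functions is described in [18]. There are three main new steps:

1. A Carleman estimate with Yafaev's function, which never differentiates the coefficients.
2. A deformation argument that reaches every contour and slope for rough media.
3. An identification of the *truncated* integral equation with a Helmholtz problem on a branched cover, whose local models belong to the same class of media.

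The results are scalar, and their constants are not explicit in the frequency. The integral equation treated is the standard direct equation of the first kind.

## 2. Setting and results

### Straight structures

Let $X$ be a Euclidean space of dimension $d\ge0$, and let $B_r=\{|x|<r\}$. A **frame** $\mathcal P$ is a family of affine subspaces, called flats, that all meet one ball and have finitely many direction spaces. A vector field is **tangent** if it is tangent to every flat. A **motion** is a flow map of a smooth, compactly supported, possibly time-dependent real tangent field.

A set or function is **straight** if it is invariant under all motions of some frame. Motions map each flat onto itself. Hence half-spaces are straight, and so is $g(\pi x)$ whenever $\pi$ is an orthogonal projection and $g$ has bounded support. Taking unions of frames shows that any function of finitely many straight functions is straight. This gives all the examples above.

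A **structure** $S=(\Omega,a,V,\mathcal V)$ consists of:

- a disjoint union $\Omega$ of finitely many open subsets of $X$, called sheets, whose images in $X$ may overlap;
- bounded real measurable functions $a,V$ on $\Omega$, with $\inf a>0$ and $V\le0$;
- a closed space $H^1_0(\Omega)\subset\mathcal V\subset H^1(\Omega)$, stable under conjugation and under multiplication by each $\chi\in C_c^\infty(X)$, such that $u\mapsto\chi u$ is compact from $\mathcal V$ to $L^2$.

It is straight if its sheets, $a$, $V$ and $\mathcal V$ are invariant under the motions of a frame, which we fix. The space $\mathcal V$ encodes boundary conditions. Several sheets are needed only in Section 7.

Write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Omega,a\,dx)$. Put $\|u\|_1^2=\|u\|^2+\|\nabla u\|^2$, and let $\|\cdot\|_{-1}$ be the norm of the dual $\mathcal V'$. We identify $f\in L^2$ with the functional $v\mapsto\int afv$. Let $H$ be the self-adjoint operator of the form
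$$h(u,v)=\int a(\nabla u\cdot\nabla\bar v+Vu\bar v),\qquad u,v\in\mathcal V.$$
Equation (1) is $(H-E)u=f$, with $E=\inf k^2>0$ and $V=E-k^2$.

For a unit vector $\omega$, write $x=s\omega+y$ with $y\perp\omega$.

**Lemma 1.** *In some cone $C_\omega=\{s>1/\delta,\ |y|<\delta s\}$, a straight structure agrees with the cylinder $S^\omega$ over a straight structure $S_\omega$ on $\omega^\perp$. The cylinder is straight. Its sheets and coefficients are independent of $s$, and its space is*
$$\mathcal V^\omega=L^2(\mathbb R;\mathcal V_\omega)\cap H^1(\mathbb R;L^2).$$

Here two spaces agree in an open set if they have the same elements with compact support there. We call $S_\omega$ a **cross-section**. We call $S$ **open** if neither $S$ nor any iterated cross-section has a compactly supported eigenfunction with positive eigenvalue.

Openness excludes sealed cavities and closed waveguides, and in practice follows from unique continuation. For example, it holds for Lipschitz $a$ if neither $\Omega$ nor any iterated cross-section of positive dimension has a bounded component.

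A **Lipschitz partition** is a family $D_1,\dots,D_N$ of disjoint, uniformly Lipschitz open sets whose closures cover $X$. Cross-sections of straight Lipschitz partitions are again such partitions. If $\Omega=X$ and $a$ is Lipschitz on each piece of such a partition, then $S$ is open, by the following argument.

**Unique continuation across a partition.** Each $D_j$ has density $1/2$ at almost every boundary point. So the points lying in three closures form a closed set of zero $(d-1)$-dimensional measure, and its complement is connected. Near each point of the complement there is at most one interface, a Lipschitz graph. A solution vanishing on one side solves, across the interface, the equation with coefficients extended from the other side. By standard unique continuation it vanishes on both sides. Thus vanishing propagates throughout $X$.

### Complex scaling

Call a smooth convex function $F$ **admissible** if $\nabla F$ is tangent and $\nabla F(x)-x$ is straight. Lemma 2 provides admissible functions that are constant on any prescribed ball. For axis-parallel geometries, Cartesian contours as in [1] are included: take $\partial_jF=\psi_j(x_j)$, with $\psi_j$ nondecreasing, zero on a long interval about $0$, and of slope one far away.

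For $Z:X\to X\otimes\mathbb C$ with Jacobian matrix $M$ and $J=\det M$, define the symmetric bilinear form
$$\mathfrak p_{Z,z}(u,v)=\int aJ\big(M^{-T}\nabla u\cdot M^{-T}\nabla v+(V-z)uv\big).$$
Let $P_Z(z):\mathcal V\to\mathcal V'$ be its operator, so that $P_{\rm id}(z)=H-z$. By symmetry, such an operator is invertible as soon as it is bounded below.

In the spirit of [1], call a function $u$, locally in $\mathcal V$, **outgoing** if the following holds. The map $t\mapsto u\circ(\mathrm{id}+t\nabla F)$, defined for small real $t$, continues holomorphically along $i[0,\infty)$ in $H^1$ of each bounded set, and its values on $i(0,\infty)$ lie in $\mathcal V$.

**Theorem A.** *Let $S$ be straight and open, and let $E>0$. A square-integrable weak solution of $Hu=Eu$ outside a ball vanishes outside a larger ball. In particular, $H$ has no positive eigenvalue.*

**Theorem B.** *Let $S$ be straight and open, $F$ admissible, $\sigma>0$, and $Z=\mathrm{id}+i\sigma\nabla F$.*

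*(i) $P_Z(z)$ is invertible for every $z\in\Lambda:=\{\operatorname{Im}z>0\}\cup(0,\infty)$.*

*Now let $E>0$, and let $f\in L^2$ have compact support in an open set $K$ on which $\nabla F=0$. Put $\tilde u=P_Z(E)^{-1}f$.*

*(ii) On each bounded set, $(H-z)^{-1}f$ continues holomorphically from $\operatorname{Im}z>0$ across $(0,\infty)$. Its value $u^+$ at $E$ is the unique outgoing solution of $(H-E)u=f$, and $u^+=\tilde u$ on $K$.*

*(iii) For large $L$, the scaled variational problem on $\{u\in\mathcal V:u=0\text{ outside }B_L\}$ has a unique solution $u_L$. There are $C,c>0$, independent of $L$ and $f$, with*
$$\|u_L-\tilde u\|_1\le Ce^{-cL}\|f\|.$$

### The integral equation

Let $d\ge2$ and $\Omega=X$. Suppose $a=a_j$ and $k=k_j$ are constant on the pieces $D_j$ of a straight Lipschitz partition, all invariant under the motions of our frame. Keep the notation of Theorem B. The complexified free-space Green's functions are
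$$G_j(x,y)=\frac i4\Big(\frac{k_j}{2\pi r}\Big)^{d/2-1}H^{(1)}_{d/2-1}(k_jr),\qquad r=\sqrt{(Z(x)-Z(y))\cdot(Z(x)-Z(y))}.$$

Consider tuples $w=(w_j)$ with $w_j\in H^1(X\setminus\partial D_j)$. Let $\gamma^-w$ and $\gamma^+w$ be the tuples of traces from inside and outside $D_j$, and put $[w]=\gamma^-w-\gamma^+w$. Let $\partial^\pm w$ be the conormal traces $a_jJM^{-2}\nabla w_j\cdot n_j$, where $n_j$ points out of $D_j$.

For an open set $U$, define the single-trace spaces
$$\mathbb D_U=\overline{\{(\varphi|_{\partial D_j})_j:\varphi\in C_c^\infty(U)\}},\qquad \mathbb N_U=\overline{\{(q\cdot n_j)_j:q\in C_c^\infty(U)^d\}}.$$
The closures are taken in $\prod H^{1/2}(\partial D_j)$ and $\prod H^{-1/2}(\partial D_j)$. Write $(\mu\mid g)$ for the bilinear pairing of these products. Put
$$u^{\rm in}_j=\int_{D_j}G_j(\cdot,y)f(y)\,dy,\qquad \mathcal G(g,\mu)_j=\frac1{a_j}\int_{\partial D_j}\big(G_j(\cdot,y)\mu_j(y)-\partial_yG_j(\cdot,y)g_j(y)\big)\,dS,$$
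where $\partial_y$ is the conormal derivative.

The single-trace, or PMCHWT, equation [19], complexified and truncated to $U$, asks for $(g,\mu)\in\mathbb D_U\times\mathbb N_U$ such that $w=u^{\rm in}+\mathcal G(g,\mu)$ satisfies
$$(\partial^+w\mid g')-(\mu'\mid\gamma^+w)=0\qquad\text{for all }(g',\mu')\in\mathbb D_U\times\mathbb N_U.\tag{2}$$

**Theorem C.** *The integral operator in (2) is invertible for $U=X$, and then $w_j=\tilde u$ in $D_j$. For $U=B_L$ and large $L$, it is invertible uniformly in $L$, and*
$$\sum_j\|w_j-\tilde u\|_{H^1(D_j)}\le Ce^{-cL}\|f\|.$$

Theorem D is stated in Section 8.

## 3. Geometry and identities

### Proof of Lemma 1

Let $\mathcal P^\omega$ consist of the flats parallel to $\omega$. For small $\delta$, no other flat meets $C_\omega$. So every field supported in $C_\omega$ and tangent to $\mathcal P^\omega$ is tangent to $\mathcal P$. In particular, translating a compact set along $\omega$ within $C_\omega$ is the restriction of a motion. The sheets and coefficients are therefore independent of $s$ there, and extend to a cylinder.

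Let $\mathcal V^\omega$ be the closure of the set of $\omega$-translates of elements of $\mathcal V$ with compact support in $C_\omega$. It agrees with $\mathcal V$ in $C_\omega$. The resulting structure is invariant under the motions of $\mathcal P^\omega$, since each can be translated into the cone.

Put $\mathcal V_\omega=\{w:g\otimes w\in\mathcal V^\omega\text{ for all }g\in C_c^\infty(\mathbb R)\}$. This space inherits the axioms, with frame $\{P\cap\omega^\perp:P\in\mathcal P^\omega\}$. For $u\in\mathcal V^\omega$ and test functions $g,g_1$,
$$g(s)\int g_1(t)u(t,y)\,dt=\int g(s)g_1(s+t)u(s+t,y)\,dt\in\mathcal V^\omega.$$
So $u$ takes values in $\mathcal V_\omega$. Conversely, sums of products $g\otimes w$ are dense in $L^2(\mathbb R;\mathcal V_\omega)\cap H^1(\mathbb R;L^2)$. ∎

The same proof applies to straight functions. Finitely many cones cover the complement of a ball. By induction on $d$, a smooth straight function is therefore bounded together with all its derivatives.

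If $F$ is admissible, then $F''\omega=\omega$ in $C_\omega$, after shrinking the cone. Hence in $C_\omega$,
$$F=\tfrac12s^2+c_\omega s+F_\omega(y),\qquad F''=1\oplus F_\omega'',\tag{3}$$
and $F_\omega$ is admissible for $S_\omega$.

### Localization

For large $r$, dilating a fixed partition of unity gives $\sum\chi_i^2=1$ with $|\nabla\chi_i|\le C/r$. Here $\chi_0$ is supported in $B_r$ and each other $\chi_i$ in a cone $C_{\omega_i}$. Each of our forms satisfies
$$|\mathfrak p(\chi u,v)-\mathfrak p(u,\chi v)|\le C\|\nabla\chi\|_\infty\|u\|_1\|v\|_1 .$$
Thus, if a model operator $P_i$ and its space agree with $P$ and its space near $\operatorname{supp}\chi_i$, then
$$\|P_i\chi_iu\|_{-1}\le C\|Pu\|_{-1}+Cr^{-1}\|u\|_1.\tag{4}$$

### Two convex functions

Let $\mathcal A$ be a finite family of subspaces, closed under intersection, containing $X$, $\{0\}$ and the directions of the flats. Put $d_Y=\operatorname{dist}(\cdot,Y)$. Choose $\ell$ so that each flat with direction $Y$ lies in the tube $\{d_Y<\ell\}$.

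Call a smooth function $\psi$ **adapted** if $\nabla\psi\in Y$ on this tube for every $Y\in\mathcal A$. Equivalently, $\psi$ depends there only on the projection $\pi_Yx$. Then $\nabla\psi$ is tangent and $\Delta\psi$ is adapted.

**Lemma 2** (after Graf and Yafaev).

*(a) There is an adapted admissible $F_1\ge\frac12$ with $F_1-\frac12|x|^2$ bounded. For $R\ge1$, the function $F_R=R^2F_1(\cdot/R)$ has the same properties and is constant on $B_{R\ell}$.*

*(b) There is a convex function $m$, positively homogeneous of degree one, smooth and positive away from $0$, such that $\nabla m(x)\in Y$ whenever $Y\in\mathcal A$ and $d_Y(x)<\ell\, m(x)$.*

*Proof.* Choose $\kappa$ with $d_{Y\cap Y'}^2\le\kappa(d_Y^2+d_{Y'}^2)$ for all $Y,Y'\in\mathcal A$, and choose $q>2+\kappa(2+\ell^2)$. Let $c_Y$ be independent random variables with smooth densities supported in $[q^n,2q^n]$, where $n=\operatorname{codim}Y$. Set
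$$2F_1=\mathbb E\max_Y\big(c_Y+|\pi_Yx|^2\big)=|x|^2+\mathbb E\max_Y\big(c_Y-d_Y^2\big).$$
This is smooth and convex, and the last term lies in $[1,2q^d]$.

Suppose $Y'$, of codimension $n$, attains the maximum at $x$. Comparison with $X$ gives $d_{Y'}^2<2q^n$. Hence $\nabla F_1-x$ depends only on those vectors $\pi_{Y^\perp}x$ whose squared length is below $2q^d$, so it is straight.

If also $d_Y(x)<\ell$ and $Y'\not\subset Y$, then
$$c_{Y\cap Y'}-d_{Y\cap Y'}^2\ge q^{n+1}-\kappa(2q^n+\ell^2)>2q^n\ge c_{Y'},$$
a contradiction. So only subspaces of $Y$ contribute in its tube, and $F_1$ is adapted. The claims about $F_R$ follow by scaling.

Let $m$ be the Minkowski gauge of the convex body $\{F_1\le F_1(0)+1\}$. On its boundary, convexity gives $x\cdot\nabla F_1\ge1$. So $m$ is smooth away from $0$, and $\nabla m(x)$ is parallel to $\nabla F_1(x/m(x))$. This proves (b). ∎

### Commutator identities

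Let $W$ be a real, compactly supported tangent field with flow $\Psi_t$. The maps $U_tv=(\det\Psi_t')^{1/2}v\circ\Psi_t$ preserve $\mathcal V$ and the pairing $\int auv$. For $v\in H^1$, their $L^2$ derivative at $t=0$ is $W\cdot\nabla v+\frac12v\operatorname{div}W$. Differentiating the pairing gives
$$\int a\operatorname{div}(uvW)=0,\qquad u,v\in H^1(\Omega).\tag{5}$$

Let $\psi$ be adapted, with bounded derivatives of orders two to four, and put $T_\psi=2\nabla\psi\cdot\nabla+\Delta\psi$. We claim that if $v\in\mathcal V$ and $(1+|x|)(H-E)v\in L^2$, then
$$\operatorname{Re}\langle(H-E)v,T_\psi v\rangle=\int a\big(2\psi''\nabla v\cdot\nabla\bar v-\tfrac12\Delta^2\psi\,|v|^2\big).\tag{6}$$

To prove this, put $h_t(u,v)=h(U_tu,U_tv)$. Since $a$ and $V$ are invariant, a change of variables gives $h_t=h+t\dot h+O(t^2)$ in form norm, where
$$\dot h(v,v)=\operatorname{Re}\int a\big(2W'\nabla v\cdot\nabla\bar v+\bar v\,\nabla v\cdot\nabla\operatorname{div}W\big).$$
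Divide the identity
$$\langle U_tv,Hv\rangle-\langle Hv,U_{-t}v\rangle=(h_t-h)(v,U_{-t}v)$$
by $t$, and use that $U_{-t}v\to v$ weakly in $\mathcal V$. Together with (5), this gives
$$\operatorname{Re}\langle(H-E)v,2W\cdot\nabla v+v\operatorname{div}W\rangle=\dot h(v,v).$$
Take $W=\chi(x/n)\nabla\psi$, with $\chi=1$ near $0$, and let $n\to\infty$ by dominated convergence. Applying (5) to cutoffs of the tangent field $\nabla\Delta\psi$ now yields (6).

Two more identities follow from (5). For smooth bounded real $q$,
$$\operatorname{Re}\langle qv,T_\psi v\rangle=-\int a(\nabla\psi\cdot\nabla q)|v|^2,\tag{7}$$
provided both integrands are integrable. If $\phi$ is adapted, $(H-E)u=f$ and $v=e^\phi u$, then
$$(H-E)v=|\nabla\phi|^2v-T_\phi v+e^\phi f\tag{8}$$
when tested against compactly supported elements of $\mathcal V$.

## 4. Proof of Theorem A

For admissible $F$, put $Q(u)=\int aF''\nabla u\cdot\nabla\bar u\ge0$.

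**Lemma 3** (Mourre estimate). *Suppose no iterated cross-section of $S$ has a positive eigenvalue. Given $E_0,\varepsilon>0$, there are $C,r$ such that, for all $E\le E_0$ and $u\in\mathcal V$,*
$$Q(u)\ge(E-\varepsilon)\|u\|^2-C\|(H-E)u\|_{-1}^2-C\|1_{B_r}u\|^2.$$
*If $H$ has no positive eigenvalue either, the last term can be omitted.*

*Proof.* Only $E\in[\varepsilon,E_0]$ matters. We use induction on $d$. For $d=0$, both claims follow from $H=V\le0$.

On a cylinder, take the Fourier transform in $s$. By (3),
$$Q^\omega(u)=\int\big(\xi^2\|\hat u(\xi)\|^2+Q_\omega(\hat u(\xi))\big)\,d\xi.$$
For $\xi^2>E_0$, the integrand is at least $E\|\hat u\|^2$. For $\xi^2\le E_0$, apply the second claim to $S_\omega$ at energy $E-\xi^2$. This proves the estimate on $S^\omega$ without the last term.

Apply that estimate to $\chi_iu$ for $i\ge1$, and use $Q(\chi_0u)\ge0$. Combine the results using (4) and
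$$\sum Q(\chi_iu)=Q(u)+O(r^{-2})\|u\|^2,\qquad\|u\|_1\le C\|u\|+C\|(H-E)u\|_{-1}.$$
For large $r$, we get the first claim with $2\varepsilon$ in place of $\varepsilon$, which suffices.

If the second claim fails, there are $\|u_n\|=1$ and $E_n\to E\in[\varepsilon,E_0]$ with
$$Q(u_n)+n\|(H-E_n)u_n\|_{-1}^2<E_n-\varepsilon.$$
The sequence is bounded in $\mathcal V$. Every weak limit solves $Hu=Eu$ and so is zero. Local compactness gives $1_{B_r}u_n\to0$, contradicting the first claim with $\varepsilon/2$. ∎

We prove Theorem A by induction on $d$. The case $d=0$ is trivial, and the induction hypothesis makes the first claim of Lemma 3 available.

Let $u$ be as in the theorem. Testing the equation with $\chi^2u$ for cutoffs $\chi$ shows that $\nabla u\in L^2$ far out. Multiply $u$ by a function of $F_1$ that vanishes on a large ball and equals one near infinity. By (5), we may then assume that $u\in\mathcal V$ and $(H-E)u=f$, where $f\in L^2$ has compact support. The same test with weights shows that $e^{\alpha|x|}u\in L^2$ implies $e^{\alpha|x|}\nabla u\in L^2$.

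### Step 1: decay faster than every exponential

Fix $F=F_R$ with $R$ so large that $|\Delta^2F|\le E/2$. Put
$$\rho=\sqrt{2F},\qquad\eta=|\nabla\rho|^2,\qquad\partial_F=\nabla F\cdot\nabla.$$
Then $\partial_F\rho=\eta\rho$ and $\partial_F\eta=2F''\nabla\rho\cdot\nabla\rho-2\eta^2$. If $|x|\to\infty$ with $x/|x|\to\omega$, then $\nabla\rho\to\omega$. So (3) shows that $\eta\to1$ and $\partial_F\eta\to0$ at infinity.

Suppose $\alpha_0=\sup\{\alpha\ge0:e^{\alpha\rho}u\in L^2\}$ is finite. Given $0<\gamma<1$, set
$$\alpha=\max(0,\alpha_0-\gamma/2),\qquad\phi=\phi_n=\alpha\rho+\frac{\gamma\rho}{1+\rho/n},\qquad v_n=\frac{e^{\phi}u}{\|e^{\phi}u\|}.$$
Since $\alpha+\gamma>\alpha_0$, the denominators tend to infinity. Hence $v_n\to0$ in $H^1$ of bounded sets.

Let a prime denote $d/d\rho$, and put $g=\phi'/\rho>0$. Then
$$T_\phi=gT_F+\partial_Fg,\qquad|\nabla\phi|^2=\phi'^2\eta.$$
With constants independent of $n$ and $\gamma$,
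$$|\phi'-\alpha_0|\le\gamma,\qquad|\rho\phi''|\le C\gamma,\qquad g+|\partial_Fg|+|\partial_F^2g|\le C/\rho.$$
Thus $q=|\nabla\phi|^2-\partial_Fg$ satisfies $|\partial_Fq|\le C\gamma+o(1)$ as $|x|\to\infty$, uniformly in $n$.

Pair (8) with $T_Fv_n$ and use (6) and (7). All terms are integrable. Indeed, if $\alpha>0$ then $\alpha<\alpha_0$, while if $\alpha=0$ then $\phi'=O(\rho^{-2})$ for fixed $n$. As $n\to\infty$ we obtain
$$2Q(v_n)+\|g^{1/2}T_Fv_n\|^2=\int a\big(\tfrac12\Delta^2F-\partial_Fq\big)|v_n|^2+o(1)\le\frac E4+C\gamma+o(1).\tag{9}$$

Since $g$ and $\partial_Fg$ tend to zero at infinity uniformly in $n$, this bound and local convergence give $T_\phi v_n\to0$ in $L^2$. By (8),
$$\|(H-E-\alpha_0^2)v_n\|\le C\gamma+o(1).$$
Lemma 3, at energy $E+\alpha_0^2$ with $\varepsilon=E/2$, now gives $Q(v_n)\ge E/2-C\gamma^2-o(1)$. This contradicts (9) for small $\gamma$. Hence $\alpha_0=\infty$.

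### Step 2: a Carleman estimate

Fix $0<\varepsilon\le1$. Choose a smooth convex function $p$, constant on $(-\infty,1]$, with $p'(t)=1-t^{-\varepsilon}$ for $t\ge2$. By Lemma 2(b), $\psi=p(m)$ is convex and adapted. On $\{m\ge2\}$, homogeneity gives
$$\psi''\nabla\psi\cdot\nabla\psi\ge p''p'^2|\nabla m|^4\ge cm^{-1-\varepsilon},\qquad|\Delta^2\psi|\le Cm^{-3}.\tag{10}$$

Put $\phi=\tau\psi$ and $v=e^\phi u$. Step 1 allows us to pair (8) with $T_\phi v$. By (6) and (7),
$$\int a\Big(2\phi''\nabla v\cdot\nabla\bar v+\big(2\phi''\nabla\phi\cdot\nabla\phi-\tfrac12\Delta^2\phi\big)|v|^2\Big)+\|T_\phi v\|^2=\operatorname{Re}\langle e^\phi f,T_\phi v\rangle.$$
The gradient term is nonnegative, so
$$\int a\Big(2\tau^3\psi''\nabla\psi\cdot\nabla\psi-\frac\tau2\Delta^2\psi\Big)e^{2\tau\psi}|u|^2\le\frac14\|e^{\tau\psi}f\|^2.\tag{11}$$

Choose $m_0\ge2$ with $\operatorname{supp}f\subset\{m\le m_0\}$. For large $\tau$, (10) and (11) give
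$$\int_{m\ge2}m^{-1-\varepsilon}e^{2\tau\psi}|u|^2\le Ce^{2\tau p(m_0)}.$$
Letting $\tau\to\infty$ shows that $u=0$ on $\{m>m_0\}$. Finally, openness excludes compactly supported eigenfunctions. ∎

## 5. Proof of Theorem B(i) and (ii)

We prove (i) by induction on $d$. For $d=0$, the operator is $V-z$, which is invertible on $\Lambda$.

### Step 1: the Fredholm property

Here $M=I+i\sigma F''$ is symmetric, and
$$\mathfrak p(u,\bar u/J)=\int a\Big(M^{-2}\nabla u\cdot\big(\nabla\bar u-\bar u\,\nabla J/J\big)+(V-z)|u|^2\Big).\tag{12}$$
The eigenvalues of $M$ have arguments in $[0,\theta]$ for some $0<\theta<\pi/2$. Those of $e^{i\theta}M^{-2}$ therefore have arguments in $[-\theta,\theta]$. Hence
$$\operatorname{Re}\,e^{i\theta}\mathfrak p(u,\bar u/J)\ge c\|u\|_1^2-\big(C+\operatorname{Re}(e^{i\theta}z)\big)\|u\|^2.\tag{13}$$
In particular, $P_Z(z)$ is invertible at $z=-te^{-i\theta}\in\Lambda$ for large $t$.

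By (3), the Fourier transform turns the scaled cylinder operator into the family
$$(1+i\sigma)\,P_\omega\big(z-\xi^2(1+i\sigma)^{-2}\big),\qquad\xi\in\mathbb R,$$
where $P_\omega$ is the scaled operator of the cross-section. If $z\in\Lambda$, the shifted parameter lies in $\Lambda$. So each fibre is invertible by induction. For large $|\xi|$, (13) gives a uniform lower bound in the fibre norm $(\|w\|_1^2+\xi^2\|w\|^2)^{1/2}$. Thus the cylinder operator is invertible.

Apply this to $\chi_iu$ for $i\ge1$, and apply (13) to $\chi_0u$. By (4), for large $r$,
$$\|u\|_1\le C\|P_Z(z)u\|_{-1}+C\|1_{B_r}u\|.$$
By local compactness, $P_Z(z)$ has closed range and finite-dimensional kernel. By symmetry it is Fredholm of index zero. Since $\Lambda$ is connected, the analytic Fredholm theorem shows that $P_Z(z)^{-1}$ is meromorphic near $\Lambda$.

### Step 2: invertibility does not depend on the contour

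Fix $z_0\in\Lambda$. Join two maps of the form $\mathrm{id}+i\sigma\nabla F$ by a segment $Z_\lambda$, $0\le\lambda\le1$. Each $Z_\lambda$ has the same form, since admissible functions form a convex set. The set of $\lambda$ for which $P_{Z_\lambda}(z_0)$ is not invertible is closed. We show that it is open.

Let $\lambda_0$ belong to this set, and choose $z_1$ with $P_{Z_{\lambda_0}}(z_1)$ invertible. The form depends only on $M$, and does so holomorphically for $M$ near $M_{\lambda_0}$ in $L^\infty$. Define $A_Mu=P_M(z_1)^{-1}(Ju)$ on $\mathcal V$, so that
$$P_M(z)=P_M(z_1)\big(I-(z-z_1)A_M\big).$$
By Step 1, $(z_0-z_1)^{-1}$ is an isolated eigenvalue of $A_{M_{\lambda_0}}$ of finite multiplicity. Let $\Pi_M$ be the Riesz projection for a small circle around it. For $n\ge1$, the power sums $N_n(M)=\operatorname{tr}(A_M^n\Pi_M)$ are holomorphic, with
$$dN_n[\dot M]=n\operatorname{tr}(\dot A\,A^{n-1}\Pi).\tag{14}$$

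Fix $\lambda$ near $\lambda_0$. Replacing $Z=Z_\lambda$ by $Z\circ\Psi$, where $\Psi$ is a motion, conjugates $A_M$ by $u\mapsto u\circ\Psi$. Differentiating along a flow gives
$$dN_n[(MW)']=0$$
for every compactly supported real tangent field $W$. By complex linearity, the same holds for complex tangent fields.

On a flat with direction $Y$, tangency of $\nabla F$ implies $F''Y\subset Y$. Hence $M^{-1}$ maps complex tangent fields to complex tangent fields. We may therefore take $W=\chi(x/j)M^{-1}\partial_\lambda Z$. As $j\to\infty$, the matrices $(MW)'$ converge boundedly and pointwise to $\partial_\lambda M$. The corresponding operators $\dot A$ converge strongly. Since $\Pi$ has finite rank, (14) gives $\partial_\lambda N_n(M_\lambda)=0$.

All power sums of the enclosed eigenvalues are thus constant near $\lambda_0$, and so are the eigenvalues. This proves openness.

### Step 3: one invertible contour

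By Step 2, for each $z\in\Lambda$ it suffices to find one pair $(F,\sigma)$ with $P_Z(z)$ injective. If $\operatorname{Im}z>0$, any small $\sigma$ works, because $P_Z(z)=H-z+O(\sigma)$.

Let $z=E>0$ and $F=F_R$. With constants independent of $R$,
$$M^{-2}=I-2i\sigma F_R''+O(\sigma^2),\qquad\nabla J/J=O(\sigma/R).$$
Suppose $P_Z(E)u=0$ and $\|u\|=1$. For small $\sigma$, the real part of (12) gives $\|u\|_1\le C$, and hence $\|(H-E)u\|_{-1}\le C\sigma$. The imaginary part gives
$$Q(u)\le C(\sigma+1/R).$$
On the other hand, Theorem A and the second claim of Lemma 3 give $Q(u)\ge E/2-C_R\sigma^2$. Choosing first $R$ large and then $\sigma$ small yields a contradiction. This proves (i).

### Proof of (ii)

Fix a bounded open set $O\supset\operatorname{supp}f$, and choose $R$ with $\nabla F_R=0$ on $O$. Put
$$Z_{t,\tau}=\mathrm{id}+t\nabla F+\tau\nabla F_R,\qquad u(t,\tau,z)=P_{Z_{t,\tau}}(z)^{-1}f.$$
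By (i) and self-adjointness, this is holomorphic near all points with $t,\tau\in i[0,\infty)$ and $z\in\Lambda$, except those with $t=\tau=0$ and $z$ real.

For small real $t,\tau$, the linear isotopy from the identity to $Z_{t,\tau}$ maps each flat onto itself. So $Z_{t,\tau}$ agrees with a motion on each bounded set, and preserves $S$. It fixes $\operatorname{supp}f$ pointwise. Therefore, for $\operatorname{Im}z>0$,
$$u(t,\tau,z)=\big((H-z)^{-1}f\big)\circ Z_{t,\tau}.$$
On $O$ this is independent of $\tau$. By the identity theorem, $\partial_\tau u=0$ on $O$ throughout the parameter set.

It follows that $u(0,i,z)$ continues $(H-z)^{-1}f$ on $O$ across $(0,\infty)$. Since $O$ is arbitrary, this defines $u^+$. Continuing in $z$ also gives, on $O$,
$$u(t,i,E)=u^+\circ(\mathrm{id}+t\nabla F)\qquad\text{for small real }t.$$
The left side is holomorphic along $i[0,\infty)$. At $t=i\sigma$ it equals $u(i\sigma,0,E)=\tilde u$ on $O$. Hence $u^+$ is outgoing. On $K$ the continuation is constant in $t$, so $u^+=\tilde u$ there.

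Conversely, the continuation of any outgoing solution satisfies the scaled equation, by the identity theorem. By (i), it is determined on $i(0,\infty)$, and hence at $t=0$. ∎

## 6. Truncation

From now on $z=E$. For bounded smooth real $\phi$ with $|\nabla\phi|\le c$, we have $e^\phi P_Ze^{-\phi}=P_Z+O(c)$. Taking bounded approximations to $c\sqrt{1+|x|^2}$, with $c$ small, gives
$$\|e^{c|x|}\tilde u\|+\|e^{c|x|}\nabla\tilde u\|\le C\|f\|.\tag{15}$$

The remaining issue is stability. Each of our two truncations assigns to an open set $U$ a closed subspace $\mathcal V_U$ of $H^1$, and likewise a space $\mathcal V_U^\omega$ for each cylinder. Both assignments have these properties:

- the spaces are stable under smooth cutoffs;
- they agree wherever the media and the sets $U$ agree;
- composition with a smooth shear $(s,y)\mapsto(s+b(y),y)$, with $\nabla b$ bounded, maps $\mathcal V^\omega_U$ onto the space of the preimage of $U$.

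**Lemma 4.** *Suppose $\mathfrak p$ is invertible on $\mathcal V_X$ and $\mathcal V_\emptyset$, and each cylinder form $\mathfrak p^\omega$ is invertible on $\mathcal V^\omega_{\{s<0\}}$. Then $\mathfrak p$ is invertible on $\mathcal V_{B_L}$, uniformly for large $L$.*

*Proof.* Fix $\omega$. For small $\delta$, choose a smooth function $\beta$ on $\omega^\perp$ with $|\nabla\beta|\le C\delta$ and $\beta(y)=\sqrt{1-|y|^2}$ for $|y|\le\delta$. The shear with $b(y)=L\beta(y/L)$ preserves volume and the coefficients of the cylinder. It therefore changes $\mathfrak p^\omega$ by $O(\delta)$ in norm.

Hence, for some $\delta=\delta_\omega$, the form $\mathfrak p^\omega$ is invertible on $\mathcal V^\omega_{\{s<L\beta(y/L)\}}$, uniformly in $L$. If $\delta_\omega$ is small and $L$ is large, this model agrees with the problem on $\mathcal V_{B_L}$ in the ball $B(L\omega,\delta_\omega L)$.

Cover the unit sphere by finitely many balls $B(\omega,\delta_\omega)$, and add the sets $\{|x|<1\}$ and $\{|x|>1\}$. Dilate a subordinate partition of unity by $L$. Each piece has a uniformly invertible model, so (4) gives
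$$\|u\|_1\le C\|Pu\|_{\mathcal V_{B_L}'}+CL^{-1}\|u\|_1,\qquad u\in\mathcal V_{B_L}.$$
Absorb the last term and use symmetry. ∎

### Proof of Theorem B(iii)

Take $\mathcal V_U=\{u\in\mathcal V:u=0\text{ outside }U\}$. Only the half-cylinder hypothesis needs checking. For $u\in\mathcal V^\omega_{\{s<0\}}$ and $v\in\mathcal V^\omega$, reflection symmetry gives
$$\mathfrak p^\omega\big(u(s)-u(-s),v\big)=\mathfrak p^\omega\big(u,1_{s<0}(v(s)-v(-s))\big).$$
The last test function lies in $\mathcal V^\omega_{\{s<0\}}$ by Lemma 1. So the lower bound on the cylinder implies one on the half-cylinder.

Lemma 4 and Galerkin orthogonality now give
$$\|u_L-\tilde u\|_1\le C\inf_{v\in\mathcal V_{B_L}}\|v-\tilde u\|_1.$$
Take $v=\chi_L\tilde u$, where $\chi_L\in C_c^\infty(B_L)$ equals one on $B_{L-1}$ and has uniformly bounded gradient. Then apply (15). ∎

## 7. Proof of Theorem C

### Step 1: layer potentials

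Let $\mathfrak p_j$ be the scaled form with constants $a_j,k_j$ on all of $X$. By Theorem B, its operator $P_j$ on $H^1(X)$ is invertible. We show that $P_j^{-1}$ has kernel $G_j$.

For $Z_t=\mathrm{id}+t\nabla F$ we have $Z_t(x)-Z_t(y)=(I+tB)(x-y)$, where $B\ge0$ is an average of $F''$. For $t$ near $[0,i\sigma]$, the ratio $r^2/|x-y|^2$ therefore stays in a compact subset of $\mathbb C\setminus(-\infty,0]$. So the kernel is holomorphic in $t$, with a locally integrable bound.

For $\operatorname{Im}k_j^2>0$ and small real $t$, the kernel formula is a change of variables. Test it against compactly supported functions, continue to $t=i\sigma$, and let $k_j$ become real. This proves the formula.

Given $g_j\in H^{1/2}$ and $\mu_j\in H^{-1/2}$, invertibility of $P_j$ gives a unique $w_j\in H^1(X\setminus\partial D_j)$ with
$$[w_j]=g_j,\qquad\mathfrak p_j(w_j,v)=(\mu_j\mid\gamma v)\quad\text{for all }v\in H^1(X).\tag{16}$$
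Take $v=P_j^{-1}\varphi$ with $\varphi\in C_c^\infty(X\setminus\partial D_j)$. Green's formula gives
$$a_j\int\varphi w_j=(\mu_j\mid\gamma v)-(\partial v\mid g_j),$$
so $w=\mathcal G(g,\mu)$. By (16), $\partial^-w-\partial^+w=\mu$, and $\|w\|_1$ is comparable to $\|g\|_{H^{1/2}}+\|\mu\|_{H^{-1/2}}$.

### Step 2: the branched cover

Define a structure $S_U$ with $N$ sheets $X\setminus\partial D_j$. On sheet $j$, put $a=a_j$ and $V=E-k_j^2$. Its scaled form is $\mathfrak p=\sum\mathfrak p_j$, and its space is
$$\mathcal V_U=\big\{w:[w]\in\mathbb D_U,\ \ (\mu'\mid\gamma^-w)=0\text{ for all }\mu'\in\mathbb N_U\big\}.$$
The second condition says that $\sum1_{D_j}w_j\in H^1(U)$. These spaces are closed, local and stable under cutoffs, and they are transported by smooth bi-Lipschitz diffeomorphisms. Local compactness holds because the $D_j$ are Lipschitz. Thus the axioms of Sections 2 and 6 are satisfied.

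Outside $\overline U$, the conditions say that no $w_j$ jumps. Inside $U$, near an interface shared only by $D_i$ and $D_l$, they say
$$\gamma^-w_i=\gamma^-w_l,\qquad\gamma^+w_i=\gamma^+w_l.$$
So sheets $i$ and $l$ are glued crosswise along the retained part of the interface.

We claim that $S_U$ is open in each of the following cases:

- $U=\emptyset$ or $U=X$;
- $U$ is a half-space, and the partition is invariant along its normal.

This class is closed under taking cross-sections. Indeed, for a cylindrical partition, $\mathcal V_{\mathbb R\times U'}$ has cross-section $\mathcal V_{U'}$. This follows by multiplying by, or integrating against, test functions of the axial variable.

Remove from $X$ the points lying in three closures $\overline{D_j}$, and the points of $\partial U\cap\bigcup\partial D_j$. The removed set is closed and has zero $(d-1)$-dimensional measure. Near each remaining point, an eigenfunction consists of $N$ solutions of ordinary transmission problems across at most one Lipschitz graph. By the unique continuation argument of Section 2, simultaneous vanishing on all sheets propagates throughout $X$. This proves the claim.

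Theorem B now gives invertibility on $\mathcal V_X$ and $\mathcal V_\emptyset$. For the cylindrical partition in direction $\omega$ and $U=\{s<0\}$, use the frame $\mathcal P^\omega\cup\{\omega^\perp\}$. The structure is straight for this frame, and $\frac12s^2+F_\omega(y)$ is admissible. By (3), its scaled form is $\mathfrak p^\omega$. So Theorem B applies to it too.

By Lemma 4, $\mathfrak p$ is invertible on $\mathcal V_{B_L}$, uniformly for large $L$.

### Step 3: stability of the integral equation

Let $U=X$, or $U=B_L$ with $L$ large. By the divergence theorem, $(\mu\mid g)=0$ on $\mathbb N_U\times\mathbb D_U$.

Take $(g,\mu)\in\mathbb D_U\times\mathbb N_U$ and put $w=\mathcal G(g,\mu)$. The form of the integral operator is
$$\mathfrak b\big((g,\mu),(g',\mu')\big)=(\partial^+w\mid g')-(\mu'\mid\gamma^\pm w),$$
and both signs give the same value. For any tuple $v$ with $v_j\in H^1(X\setminus\partial D_j)$, Green's formula gives
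$$\mathfrak p(w,v)=(\mu\mid\gamma^-v)+(\partial^+w\mid[v]).\tag{17}$$
Taking $v=w'=\mathcal G(g',\mu')$ yields
$$\mathfrak b=\mathfrak p(w,w')-(\mu\mid\gamma^-w')-(\mu'\mid\gamma^-w).$$
So $\mathfrak b$ is bounded and symmetric.

Let $\varepsilon$ be the norm of the functional $\mathfrak b((g,\mu),\cdot)$ on $\mathbb D_U\times\mathbb N_U$. Then $\mu'\mapsto(\mu'\mid\gamma^-w)$ has norm at most $\varepsilon$ on $\mathbb N_U$. Extend it by Hahn–Banach and lift the resulting trace. This gives $w^0\in H^1(X)^N$ with
$$\|w^0\|_1\le C\varepsilon,\qquad w-w^0\in\mathcal V_U.$$
For $v\in\mathcal V_U$, the first term on the right of (17) vanishes and $[v]\in\mathbb D_U$. Hence $|\mathfrak p(w,v)|\le C\varepsilon\|v\|_1$. Step 2 gives $\|w-w^0\|_1\le C\varepsilon$, and then Step 1 gives
$$\|g\|_{H^{1/2}}+\|\mu\|_{H^{-1/2}}\le C\varepsilon.$$
The constants do not depend on $L$. By symmetry, $\mathfrak b$ is uniformly invertible.

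### Step 4: the error

The field $q=aJM^{-2}\nabla\tilde u$ lies in $H(\operatorname{div},X)$. So the Cauchy data $g=(\tilde u|_{\partial D_j})_j$ and $\mu=(q\cdot n_j)_j$ lie in $\mathbb D_X$ and $\mathbb N_X$. By (16),
$$1_{D_j}\tilde u=u_j^{\rm in}+\mathcal G(g,\mu)_j.$$
The exterior traces of the left side vanish. Hence $(g,\mu)$ solves (2) for $U=X$.

The densities $(\chi_Lg,\chi_L\mu)$ lie in $\mathbb D_{B_L}\times\mathbb N_{B_L}$. By (15) and the identity $\operatorname{div}q=-aJk^2\tilde u-af$, they differ from $(g,\mu)$ by at most $Ce^{-cL}\|f\|$. Uniform stability, Galerkin orthogonality and boundedness of $\mathcal G$ complete the proof. ∎

## 8. Hard-core N-body systems

We use the setting of [12, §1.2]. Let $\{X_b\}$ be a finite family of subspaces, closed under intersection and containing $X$ and $\{0\}$. Write $x^b$ for the projection of $x$ to $X_b^\perp$.

For each $X_b\ne X$, let $\Omega_b\subset X_b^\perp$ be open with compact complement. Let $V_b=V_b^{(1)}+V_b^{(2)}$ be a real potential on $\Omega_b$ such that:

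- $V_b^{(1)}$ is smooth on $\overline{\Omega_b}$, with $\partial^\alpha V_b^{(1)}=O(|x^b|^{-\varepsilon-|\alpha|})$ for some $\varepsilon\in(0,1]$;
- $V_b^{(2)}$ has bounded support and is compact from $H_0^1(\Omega_b)$ to its dual.

Let $H=-\Delta+\sum V_b(x^b)$ on $\Omega=\bigcap(\Omega_b+X_b)$, with Dirichlet conditions. The subsystem Hamiltonian on $X_c^\perp$ is defined in the same way, using those $b$ with $X_b\supset X_c$.

**Theorem D.** *Suppose that neither $H$ nor any subsystem Hamiltonian on a space of positive dimension has a compactly supported eigenfunction. Then $H$ has no positive eigenvalue.*

The hypothesis is the unique continuation assumption of [12]. It holds, for example, for any number of hard spheres with Coulomb interactions.

*Proof.* By induction, no proper subsystem has a positive eigenvalue. Under this condition, every eigenfunction $u$ of $H$ with positive eigenvalue satisfies $e^{\alpha|x|}u\in L^2$ for all $\alpha$, by [11, Theorem 2.5(1)]; see also [12, §1.2]. The potentials are infinitesimally form bounded, so the same holds for $\nabla u$.

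Apply Lemma 2 to $\{X_b\}$, with $\ell$ so large that each obstacle and each $\operatorname{supp}V_b^{(2)}$ lies in $\{|x^b|<\ell\}$. Take $\psi=p(m)$ as in Step 2 of Section 4, with the present $\varepsilon$.

The flows of cutoffs of $\nabla\psi$ leave $x^b$ fixed in that tube. They therefore preserve $\Omega$ and every $V_b^{(2)}$. So the proof of (6) applies, with the additional term
$$-\sum_b\int\big(\nabla\psi\cdot\nabla V_b^{(1)}\big)|v|^2$$
on the right. By Lemma 2(b), $\nabla\psi\cdot\nabla V_b^{(1)}$ vanishes where $|x^b|<\ell m(x)$. It is therefore $O((1+m)^{-1-\varepsilon})$ everywhere.

This adds $O(\tau(1+m)^{-1-\varepsilon})$ to the bracket in (11). For large $\tau$, (10) absorbs it on $\{m\ge2\}$. As before, $u$ has compact support, and hence $u=0$. ∎
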